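\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\angles}[1]{\langle #1 \rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Yang-Mills-Higgs]{Null structure and polynomial growth of Sobolev norms for the Yang-Mills-Higgs system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
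We prove that the Sobolev norms of Yang-Mills-Higgs fields in $1+3$ dimensions grow at most polynomially in time: $k$ covariant derivatives of the curvature are $O(|t|^{2k+\varepsilon})$ in $L^2$. This holds for large data, any compact gauge group and any three-manifold of bounded geometry, in particular every closed one. The gain over the known exponential bounds comes from a null structure of the kind found by D'Ancona, Foschi and Selberg for the Maxwell-Dirac system. It is absent from the differentiated equations, but present in the trilinear form which governs their energy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{A}

In this paper we prove polynomial bounds for the higher Sobolev norms of solutions of the Yang-Mills-Higgs system (Y-M-H) in three space dimensions. The data may be arbitrarily large, and space may be any Riemannian manifold of bounded geometry, for example $\R^3$, a torus or a sphere.

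Conservation of energy does not keep a field from migrating to high frequencies. To bound the speed of this migration is a problem raised by Bourgain \cite{B96,B00} for Hamiltonian equations in general. As far as we know, nothing better than an exponential bound was available for large Yang-Mills fields on any closed manifold, or on $\R^3$ without weighted hypotheses on the data.

The main idea is taken from the work of D'Ancona, Foschi and Selberg \cite{DFS} on the Maxwell-Dirac system. They observed that the decisive cancellations may be missing from the individual equations, and yet appear in a multilinear integral form built from the whole system, where they are measured by angles between frequencies. They called this \emph{system null structure}. They also argued that one can work in Lorenz gauge and ignore the shortcomings of the potential, since only the field matters. Their aim was local existence for rough data. We apply both ideas to smooth solutions over long times.

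For us the relevant form is the cubic term in the energy identity for $k$ covariant derivatives of the field. Commuting a derivative through the equations produces an electric and a magnetic term. Their sum is not a null form: it does not vanish on two parallel plane waves. It is, however, orthogonal to any third wave moving in the same direction, and so the trilinear form does vanish.

It is useful to compare with the usual way of propagating regularity. There one puts the product of two of the three factors in $L^1_tL^2_x$. This costs a full derivative, which is all that is available, and the outcome is a linear Gronwall inequality. We use such estimates only to control the solution on short time intervals. The trilinear form itself is integrated by parts in time, which costs just over half a derivative. The remaining half turns the exponential bound into a polynomial one.

We turn to the equations. Let $(M,h)$ be a complete, oriented Riemannian three-manifold of bounded geometry: the injectivity radius is positive, and the Riemann tensor and each of its covariant derivatives are bounded. Space-time is $\R\times M$ with the metric $-dt^2+h$. Let $G$ be a compact Lie group, with an invariant inner product on its Lie algebra $\mathfrak g$, and let $V$ be a finite-dimensional real orthogonal representation of $G$. We fix a principal $G$-bundle over $M$.

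The unknowns are a connection $A$, with curvature $F$, and a section $\phi$ of the bundle associated with $V$. We write $D_t$ and $D$ for the temporal and spatial covariant derivatives. On tensors, $D$ includes the Levi-Civita connection, and $\curl$ and $\dv$ are formed with $D$. In an oriented orthonormal frame, set
\[
 E_a=F_{0a},\qquad B_a=\tfrac12\epsilon_{abc}F_{bc},\qquad \pi=D_t\phi,\qquad w_a=D_a\phi .
\]
Define $\sJ:V\times V\to\mathfrak g$ by $\angles{\sJ(\phi,\phi'),Y}=\angles{Y\phi,\phi'}$. Then Y-M-H reads
\begin{equation}\label{A:1}
 D_tE+\curl B=-\sJ(\phi,w),\quad \dv E=-\sJ(\phi,\pi),\quad D_t\pi-\dv w=-U'(\phi),
\end{equation}
and the definitions imply the identities
\begin{equation}\label{A:2}
 D_tB=\curl E,\quad \dv B=0,\quad D_tw=D\pi+E\phi,\quad \curl w=B\phi .
\end{equation}
The potential $U$ is a $G$-invariant polynomial of degree at most four, without constant or linear term. We assume $U(\phi)\ge c|\phi|^2$ for some $c>0$. If $M$ is closed, it is enough that $U(\phi)\ge c|\phi|^2-C$, which allows the symmetry breaking potentials. The choice $V=\{0\}$ gives the pure Yang-Mills equations. The massive Maxwell-Klein-Gordon system is also included.

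Initial data consist of a connection over $M$ and fields $E,\phi,\pi$ satisfying the Gauss law, which is the second equation in \eqref{A:1}. We write
\[
 u=(E,B,\pi,w),\qquad u_j=D^ju .
\]
The energy
\[
 \mathcal E=\int_M\Bigl(\tfrac12|u|^2+U(\phi)\Bigr)
\]
is conserved and controls the $L^2$ norms of $u$ and $\phi$. The first of our two theorems controls the higher norms.

\begin{theorem}\label{A:Thm1}
Let $k\ge1$ be an integer and let $\varepsilon>0$. Assume that the data are smooth and that $\phi,u_0,\dots,u_k$ are in $L^2(M)$ at $t=0$. Then Y-M-H has a smooth solution on $\R\times M$, unique in temporal gauge, and
\begin{equation}\label{A:3}
 \norm{u_k(t)}_{L^2}\le C\bigl(\norm{u_k(0)}_{L^2}+(1+|t|)^{2k+\varepsilon}\bigr)\qquad(t\in\R).
\end{equation}
The constant $C$ depends on the data only through an upper bound for $\mathcal E$.
\end{theorem}

The proof follows the scheme of Bourgain \cite{B96}: one shows that over a short time interval the norm increases by an amount of lower order, and iterates. The work lies in the one-step estimate. Global existence comes out of the same iteration, so we do not need to assume it.

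We now recall earlier results. Global regularity for Y-M-H on Minkowski space is due to Eardley and Moncrief \cite{EM}. For Yang-Mills it was extended to finite energy data by Klainerman and Machedon \cite{KM95}, see also \cite{Oh,ST}, and to curved space-times by Chru\'sciel and Shatah \cite{CS}, see also \cite{Gh}. These arguments bound the higher norms exponentially at best. Much more is known on Minkowski space for data in weighted spaces, and on de Sitter space, where the fields decay \cite{CBC,Tj,WYY}. Such results have no counterpart on $\R\times M$ with $M$ closed.

Polynomial bounds for scalar equations go back to \cite{B96,St}; see \cite{PTV} for closed manifolds and \cite{AMS} for the Maxwell-Schr\"odinger system. For gauge fields, the closest work known to us is that of Keel, Roy and Tao \cite{KRT} and Gavrus \cite{Ga}. They use almost conservation laws in flat space to control norms \emph{below} the energy.

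We do not claim that the exponent $2k$ is optimal. Our hypothesis on $U$ also leaves out the massless Maxwell-Klein-Gordon system, for which the energy does not control $\phi$ in $L^2$.

The quantity estimated by Eardley and Moncrief is the maximum of the field. For this we obtain our second theorem.

\begin{theorem}\label{A:Thm2}
If the hypotheses of Theorem \ref{A:Thm1} hold with $k=2$, then for every $\varepsilon>0$ there is a constant $C$, depending on the data, such that
\[
 \norm{u(t)}_{L^\infty(M)}\le C(1+|t|)^{3+\varepsilon}\qquad(t\in\R).
\]
\end{theorem}

Consequences for black hole exteriors and expanding universes are noted in section \ref{J}.

\section{Notation}\label{B}

\subsection{Constants}
We fix $k\ge1$ and $0<\nu<1/20$, and set $\gamma=\nu/4$. Constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $M,G,V,U,k,\nu$ and on an upper bound for $\mathcal E$. The symbol $\norm{\cdot}$ denotes the spatial $L^2$ norm, $\Ball_R$ is the ball $|x|<R$ in $\R^3$, and $\angles\rho=(1+\rho^2)^{1/2}$. Mixed norms $L^qL^p$ and $L^qH^s$ are taken over $0\le t\le1$, or over a subinterval when we say so.

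\subsection{Covariant inequalities}
Kato's inequality $|\nabla|v||\le|Dv|$ and integration by parts give
\begin{equation}\label{B:1}
 \norm{v}_{L^6}\lesssim\norm{v}+\norm{Dv},\qquad
 \norm{D^jv}\lesssim\norm{v}^{1-j/k}\norm{D^kv}^{j/k}\quad(0\le j\le k)
\end{equation}
on $M$, with constants independent of the connection. In particular,
\begin{equation}\label{B:2}
 \norm{u}+\norm{\phi}+\norm{\phi}_{L^6}\lesssim1 .
\end{equation}

\subsection{Matrix notation}
Let $\sigma^a$ be the Pauli matrices, so that
\[
 \sigma^a\sigma^b=\delta^{ab}+i\epsilon_{abc}\sigma^c .
\]
For a one-form $v$ we put $\hat v=v_a\sigma^a$. The matrix product then makes the complex scalars and one-forms into a bundle of algebras, which does not depend on the choice of oriented orthonormal frame. We set
\[
 \Phi=\hat E+i\hat B,\qquad \Theta=\pi+\hat w,\qquad \cD=D_t-\sigma^aD_a,
\]
and identify $u$ with $(\Phi,\Theta)$. We write $\Phi_j=D^j\Phi$ and $\Theta_j=D^j\Theta$. The inner product of two matrices is $\frac12\re\tr(v'^*v)$, summed over tensor and gauge indices.

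Expanding $u_j$ in the frame and in real orthonormal bases of $\mathfrak g$ and $V$, we get a finite collection of complex $2\times2$ matrices. Their columns will be called the \emph{columns of $u_j$}. For $z,z'\in\C^2$ we write $(z,z')=z_1\bar z_1'+z_2\bar z_2'$ and $\det(z,z')=z_1z_2'-z_2z_1'$.

\subsection{Almost flat metrics}
A smooth metric on $\R^3$ is \emph{$\delta$-flat} if it has an oriented orthonormal frame $X_a=X_a^j\partial_j$ such that $X_a=\partial_a$ for $|x|\ge11$ and $\norm{X_a^j-\delta_a^j}_{C^{k+20}}\le\delta$. For such a metric, $\square=-\partial_t^2+\Delta$ is the scalar wave operator, and
\[
 \cD_0=\partial_t-\sigma^aX_a,\qquad
 \norm{a}_{S^i}=\norm{a}_{L^\infty H^i}+\norm{\cD_0a}_{L^1H^i}\quad(i=0,1).
\]

\subsection{Monomials}
For a pair $(\cA,\dot\cA)$ of vector-valued functions on $\R^3$ or on a ball, and for $s\ge0$, let
\[
 Z^s=\norm{\cA}_{H^{s+1}}+\norm{\dot\cA}_{H^s}.
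\]
If $\cA$ depends on time, then $\dot\cA=\partial_t\cA$ and
\[
 \cZ^s=\sup_tZ^s+\norm{\square\cA}_{L^1H^s}.
\]
Both quantities are increasing and, up to constants, logarithmically convex in $s$.

A component of $\partial_x^\alpha\cA$ has \emph{weight} $|\alpha|+1$, and a component of $\partial_x^\alpha\dot\cA$ has weight $|\alpha|+2$. A \emph{monomial of degree $n$} is a product of $n$ such factors, times a smooth coefficient with bounded derivatives. Its weight is the sum of the weights of the factors. A single factor of weight $d$ satisfies
\begin{equation}\label{B:3}
 \norm{\text{factor}}_{H^s}\lesssim Z^{\max(0,\,s+d-2)}.
\end{equation}

\section{Main estimates and iteration in time}\label{C}

Theorem \ref{A:Thm1} is reduced to the following one-step estimate.

\begin{theorem}\label{C:Thm1}
There exists $\Lambda_0\ge1$, depending on the same quantities as the implicit constants, with the following property. Suppose that data as in Theorem \ref{A:Thm1} are given at time $t_0$, and that $\norm{u_k(t_0)}\le\Lambda^k$ for some $\Lambda\ge\Lambda_0$. Then a smooth solution exists for $t_0\le t\le t_0+\Lambda^{-\nu}$. On this interval $\phi,u_0,\dots,u_k$ stay in $L^2$, the energy is conserved, and
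\begin{equation}\label{C:1}
 \bigl|\norm{u_k(t)}^2-\norm{u_k(t_0)}^2\bigr|\lesssim\Lambda^{2k-1/2+4\nu}.
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{A:Thm1}, assuming Theorem \ref{C:Thm1}]
In temporal gauge, \eqref{A:1} and \eqref{A:2} give a semilinear symmetric hyperbolic system for $(A,\phi,u)$, with propagation speed one. Hence smooth solutions are unique in domains of dependence. By time reversal it suffices to consider $t\ge0$.

Define
\[
 \Lambda(t)=\bigl(\Lambda_0^{2k}+\norm{u_k(t)}^2\bigr)^{1/2k},\qquad t_0=0,\qquad t_{n+1}=t_n+\Lambda(t_n)^{-\nu},
\]
and put $\beta=1/2-5\nu$. For $t_n\le t\le t_{n+1}$, \eqref{C:1} gives
\[
 \Lambda(t)^{2k}\le\Lambda(t_n)^{2k}\bigl(1+C\Lambda(t_n)^{-1/2+4\nu}\bigr).
\]
Raising this to the power $\beta/2k\le1$, we get
\[
 \Lambda(t)^\beta\le\Lambda(t_n)^\beta+C\Lambda(t_n)^{-\nu}=\Lambda(t_n)^\beta+C(t_{n+1}-t_n).
\]
The steps have length at most one, so $\Lambda(t)^\beta\le\Lambda(0)^\beta+C(1+t)$. If the $t_n$ were bounded, the steps would therefore be bounded from below, which is absurd. Thus the solution is global, and \eqref{A:3} follows on choosing $\nu$ so small that $k/\beta\le2k+\varepsilon$.
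\end{proof}

The gain of half a derivative in \eqref{C:1} comes from the next estimate, which is proved in sections \ref{G} and \ref{H}.

\begin{theorem}\label{C:Thm2}
Let $s=1/2+\nu$, and let the metric be $\delta$-flat with $\delta$ sufficiently small. Let $a,b,c:[0,1]\times\R^3\to\C^2$ be smooth and compactly supported. Then for $\chi\in C_c^\infty(\Ball_2)$, for every unit vector $\zeta\in\C^2$ and for $0\le T\le1$,
\[
 \Bigl|\int_0^T\!\!\int\chi\det(a,b)\,(\zeta,c)\,dx\,dt\Bigr|
 \lesssim\norm{\chi}_{C^5}\norm{a}_{S^0}^{1-s}\norm{a}_{S^1}^{s}\norm{b}_{S^0}\norm{c}_{S^0}.
\]
\end{theorem}

For the flat metric this is a close relative of the null form estimates of Klainerman and Machedon \cite{KM96}. Null form estimates with variable coefficients were introduced by Sogge \cite{So}. Our proof combines the parametrix of Lax \cite{Lax} with a normal form in the manner of Shatah \cite{Sh}.

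\section{Trilinear null structure in Yang-Mills-Higgs}\label{D}

We first write the system as a pair of covariant Weyl equations. This is a version of the classical spinor form of the field equations \cite{PR}. Below, $\mathrm{Rm}*v$ denotes a contraction of the Riemann tensor with $v$.

\begin{lemma}\label{D:Lemma1}
A solution of Y-M-H satisfies
\begin{equation}\label{D:1}
 \cD\Phi=\sJ(\phi,\pi-\hat w),\qquad \cD\Theta=\Phi^*\phi-U'(\phi).
\end{equation}
Moreover, for any matrix-valued tensor $v$ with values in $\mathfrak g$ or $V$,
\begin{equation}\label{D:2}
 \cD D_lv=D_l\cD v+\tfrac12\bigl(\sigma^l\Phi+\Phi^*\sigma^l\bigr)v+\mathrm{Rm}*v .
\end{equation}
\end{lemma}

\begin{proof}
For a one-form $v$ we have $\sigma^aD_a\hat v=\dv v+i\,\widehat{\curl v}$. Combined with \eqref{A:1} and \eqref{A:2}, this gives \eqref{D:1}.

The gauge part of $[D_t,D_l]-\sigma^b[D_b,D_l]$ is $E_l-\epsilon_{bld}\sigma^bB_d$. On the other hand,
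\begin{align*}
 \sigma^l\Phi&=(E_l+iB_l)+i\epsilon_{bld}\sigma^b(E_d+iB_d),\\
 \Phi^*\sigma^l&=(E_l-iB_l)-i\epsilon_{bld}\sigma^b(E_d-iB_d).
\end{align*}
Adding these proves \eqref{D:2}.
\end{proof}

The source of the cancellation is an elementary fact about $2\times2$ matrices. If $P$ is traceless, then $-P$ is its adjugate. Hence, for any matrix $Q$,
\begin{equation}\label{D:3}
 \text{each entry of $PQ$ equals $\pm\det(\text{a column of }P,\ \text{a column of }Q)$.}
\end{equation}
This applies to $P=\Phi_j$. The columns of a plane wave solution of the Weyl equation lie in a line which depends only on the direction of propagation. So the determinant vanishes for parallel waves.

Thus $\sigma^l\Phi v$ in \eqref{D:2} is a bilinear null form, whereas $\Phi^*\sigma^lv$ is not. The next lemma shows that the latter term, and the Higgs couplings as well, become null forms in the energy identity.

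\begin{lemma}\label{D:Lemma2}
A smooth solution of Y-M-H satisfies
\begin{equation}\label{D:4}
 \partial_t|u_k|^2=\dv\mathcal F+\mathcal N+\mathcal R,
\end{equation}
where $|\mathcal F|\lesssim|u_k|^2$ and
\begin{equation}\label{D:5}
 |\mathcal R|\lesssim\Bigl(\sum_{q<k}|u_q|+|D^kU'(\phi)|\Bigr)|u_k| .
\end{equation}
In any gauge and any oriented orthonormal frame, $\mathcal N$ is the real part of a linear combination, with fixed constant coefficients, of terms
\begin{equation}\label{D:6}
 \det(a,b)\,(\zeta,c).
\end{equation}
Here $\zeta$ is a constant unit vector, and $a,b,c$ are columns of $u_{j_1},u_{j_2},u_{j_3}$ with
\begin{equation}\label{D:7}
 j_1\le k-1,\qquad j_2,j_3\le k,\qquad j_1+j_2+j_3=2k-1 .
\end{equation}
\end{lemma}

\begin{proof}
Multiplication by $\sigma^a$ is symmetric, so
\[
 \partial_t|u_k|^2=\dv\mathcal F+2\angles{\cD u_k,u_k},\qquad\mathcal F^a=\angles{\sigma^au_k,u_k}.
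\]
By \eqref{D:2} and the Leibniz rule, $\cD u_k-D^k\cD u$ consists of terms in which derivatives of $\mathrm{Rm}$ multiply some $u_q$ with $q<k$, and of terms
\[
 \sigma^l\Phi_pu_q,\qquad\Phi_p^*\sigma^lu_q\qquad(p+q=k-1).
\]
The Riemann terms go into $\mathcal R$. Pairing the other two with $u_k$, and taking the complex conjugate in the second case, we obtain
\[
 \re\tr\bigl(u_k^*\,\sigma^l\,\Phi_pu_q\bigr),\qquad\re\tr\bigl(u_q^*\,\sigma^l\,\Phi_pu_k\bigr).
\]
By \eqref{D:3}, both are of the required form.

It remains to consider $\angles{D^k\cD u,u_k}$. Since $\Phi_k$ is traceless and $\Theta_k$ is hermitian, \eqref{D:1} shows that it equals
\[
 -\angles{D^k\sJ(\phi,w_a),D^kE_a}+\angles{D^k(E_a\phi),D^kw_a}-\angles{D^kU'(\phi),D^k\pi}.
\]
The last term goes into $\mathcal R$. Expand the first two by the Leibniz rule. The two terms in which $\phi$ is not differentiated cancel, by the definition of $\sJ$. All other terms have the form
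\[
 \angles{(D^pE_a)(D^iw),D^qw_a},\qquad p+q+i=2k-1,
\]
with one of $p,q$ equal to $k$ and with the index $a$ contracted. For each choice of the remaining indices,
\[
 D^pE_a\,D^qw_a=\tfrac12\re\tr(\Phi_p\Theta_q),
\]
so \eqref{D:3} applies again. The components of $D^iw$ are real, hence they are linear combinations of the conjugated entries of $\Theta_i$.

Finally, the two columns in a determinant cannot both be of order $k$. Interchanging them if necessary, we get \eqref{D:7}.
\end{proof}

\section{Linear and product estimates: A review}\label{E}

We need two known results. The first consists of the local Strichartz estimates for variable coefficients \cite{Ka,MSS,Ta}, combined with Sobolev embedding and the energy inequality.

\begin{lemma}\label{E:Lemma1}
For a $\delta$-flat metric with $\delta$ small, and on any interval $[0,T]$ with $T\le1$,
\begin{gather}
 \label{E:1}\cZ^j\lesssim Z^j|_{t=0}+\norm{\square\cA}_{L^1H^j}\qquad(0\le j\le k),\\
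 \label{E:2}\norm{\cA}_{L^2L^\infty}\lesssim\cZ^\gamma,\qquad
 \norm{\partial_x^\alpha\partial_{t,x}\cA}_{L^4L^4}\lesssim\cZ^{|\alpha|+1/2}\quad(|\alpha|<k).
\end{gather}
\end{lemma}

The second is Uhlenbeck's theorem \cite{Uh}, together with elliptic regularity for the resulting boundary value problem; see \cite{We}.

\begin{lemma}\label{E:Lemma2}
Let a smooth connection on the closed Euclidean ball $\overline\Ball_{10}$ have curvature $F$ with $\norm F$ sufficiently small. Then there is a smooth gauge in which $A$ is divergence free, has vanishing normal component on the boundary, and satisfies $\norm{A}_{H^1}\lesssim\norm F$. Moreover, $\norm{A}_{H^{j+1}}\lesssim\norm{dA}_{H^j}$ for $0\le j\le k$.
\end{lemma}

All the products that we meet are covered by the following lemma.

\begin{lemma}\label{E:Lemma3}
Let $\mathfrak m$ be a monomial of degree $n\ge2$ and weight $d\le k+3$.

\emph{(a)} On $\R^3$ or on $\Ball_{10}$,
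\[
 \norm{\mathfrak m}\lesssim(Z^0)^{n-1}Z^{\max(0,\,d-(n+3)/2)}.
\]

\emph{(b)} If $\cZ^0\le1$, $0\le j\le k$ and $d\le j+3$, then on any interval $[0,T]$ with $T\le1$,
\[
 \norm{\mathfrak m}_{L^1L^2}\lesssim\cZ^\gamma\cZ^j .
\]
\end{lemma}

\begin{proof}
Let $d_1\le\dots\le d_n$ be the weights of the factors. If $n\ge3$, put each factor in $H^{s_n}\subset L^{2n}$, where $s_n=\frac32(1-\frac1n)\ge1$. The indices $s_n+d_i-2$ in \eqref{B:3} are nonnegative and add up to $d-(n+3)/2$. So (a) follows by logarithmic convexity.

If $n=2$ and $d\ge3$, put the first factor in $H^1\subset L^6$ and the second in $H^{1/2}\subset L^3$, and argue in the same way. If $n=d=2$, use $H^1\subset L^4$.

Part (b) follows from (a), except when $n=2$ and $d=j+3$. In that case, if $d_1=1$, put the first factor in $L^2L^\infty$ and the second in $L^\infty L^2$. If $d_1\ge2$, put both in $L^4L^4$. By \eqref{E:2} this gives $\cZ^{d_1-3/2}\cZ^{d_2-3/2}\lesssim\cZ^0\cZ^j$.
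\end{proof}

\section{Local estimates in Lorenz gauge}\label{F}

Here we solve Y-M-H on a unit cylinder, for data which are small in a norm just above the energy. No null structure is needed at this regularity, as in \cite{PS}. With a view to rescaling, we replace $U$ by
\[
 U_r(\phi)=r^4U(\phi/r)\qquad(0<r\le1).
\]
The coefficients of $U_r$ are bounded uniformly in $r$, and the quadratic ones are $O(r^2)$. Fix $\tilde\chi\in C_c^\infty(\Ball_6)$ with $\tilde\chi=1$ on $\Ball_5$.

\begin{lemma}\label{F:Lemma}
Let $\delta$ be sufficiently small, let the metric be $\delta$-flat, and let $r^2\le\delta$. Suppose that smooth data on $\overline\Ball_{10}$ satisfy the Gauss law and
\[
 \norm\phi\le\eta,\qquad\norm{u_j}\le\eta L^j\quad(0\le j\le k),
\]
where $L\ge1$ and $\eta L^\gamma\le\delta$. Then there is a smooth solution of Y-M-H with potential $U_r$ on $[0,1]\times\Ball_7$, attaining these data up to a gauge transformation. In a suitable gauge, every column $a$ of $u_j$ satisfies
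\begin{equation}\label{F:1}
 \norm{\tilde\chi a}_{S^i}\lesssim\eta L^{i+j}\qquad(i=0,1;\ i+j\le k).
\end{equation}
Moreover,
\begin{equation}\label{F:2}
 \norm{\tilde\chi\phi}_{L^\infty L^2}\lesssim\eta,\qquad
 \norm{\tilde\chi D^kU_r'(\phi)}_{L^1L^2}\lesssim\eta L^{k-1/2}.
\end{equation}
\end{lemma}

The proof occupies the rest of this section.

\subsection{The data}
Choose the gauge of Lemma \ref{E:Lemma2}, and let $\cA=(A,\phi)$ and $\dot\cA=(E,\pi)$ on $\Ball_{10}$. We have $\norm A_{H^1}\lesssim\eta$ and
\[
 \norm\phi_{H^1}\lesssim\eta+\norm A_{L^3}\norm\phi_{L^6}.
\]
Hence $Z^0\lesssim\eta$.

Let $1\le j\le k$. The partial derivatives of order $j$ of $dA$, $E$, $\pi$ and $\partial_x\phi$ are linear combinations of components of $u_j$, of single factors of weight at most $j+1$, and of monomials of degree at least two and weight at most $j+2$. Lemmas \ref{E:Lemma2} and \ref{E:Lemma3}(a) give
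\[
 Z^j\lesssim\eta L^j+Z^{j-1}+\eta Z^j .
\]
By induction, $Z^j\lesssim\eta L^j$ for $0\le j\le k$.

\subsection{The reduced equations}
Add the temporal component, with data $A_0=0$ and $\partial_tA_0=\nabla^jA_j$, and include it in $\cA$. Multiply all the data by a cut-off which is supported in $\Ball_{10}$ and equals one on $\Ball_9$. The bounds for $Z^j$ persist, now on $\R^3$.

In Lorenz gauge, $\nabla^\mu A_\mu=0$, Y-M-H becomes a system of wave equations
\begin{equation}\label{F:3}
 \square\cA=\mathcal L+\mathcal Q .
\end{equation}
Here $\mathcal L$ is linear in $\cA$ and $\partial_{t,x}\cA$, with coefficients which are $O(\delta)$ in $C^k$. The term $\mathcal Q$ is a sum of monomials of degree two or three and weight at most three. We solve \eqref{F:3} on $\R^3$ with the cut-off data. By the classical local theory, the solution exists and is smooth as long as $Z^1$ stays bounded.

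On any interval $[0,T]$ of existence with $T\le1$ and $\cZ^0\le1$, \eqref{E:1} and Lemma \ref{E:Lemma3}(b) yield
\[
 \cZ^j\lesssim\eta L^j+(\delta+\cZ^\gamma)\cZ^j\qquad(0\le j\le k).
\]
Also $\cZ^\gamma\lesssim(\cZ^0)^{1-\gamma}(\cZ^1)^\gamma$. Since $\eta L^\gamma\le\delta$, a continuity argument in $T$ shows that the solution exists on $[0,1]$. After interpolation we have
\begin{equation}\label{F:4}
 \cZ^s\lesssim\eta L^s\quad(0\le s\le k),\qquad\text{and in particular}\quad\cZ^\gamma\lesssim\delta .
\end{equation}

As usual (see \cite{CBC}), $\nabla^\mu A_\mu$ satisfies a linear homogeneous wave equation. Its Cauchy data vanish on $\Ball_9$, by the choice of $\partial_tA_0$ and by the Gauss law. Hence it vanishes in the domain of dependence of $\Ball_9$. This domain contains $[0,1]\times\Ball_7$, so we have a solution of Y-M-H there.

\subsection{The bounds for the field}
Each component of $u_j$ is a sum of monomials of weight at most $j+2$. So \eqref{B:3}, Lemma \ref{E:Lemma3}(a) and \eqref{F:4} bound $\tilde\chi a$ in $L^\infty H^i$ by $C\eta L^{i+j}$.

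The operator $\cD-\cD_0$ is of order zero, and its coefficients are the components of $A$ and the connection coefficients of the frame. By Lemma \ref{D:Lemma1}, $\cD_0(\tilde\chi a)$ is therefore a sum of single factors of weight at most $j+2$, and of monomials of degree at least two and weight at most $j+3$. A spatial derivative raises the weights by at most one. Thus \eqref{F:1} follows from \eqref{B:3}, Lemma \ref{E:Lemma3}(b) and \eqref{F:4}.

The first estimate in \eqref{F:2} is contained in \eqref{F:4}. For the second, note that $D^kU_r'(\phi)$ is a sum of monomials without time derivatives, of the following kinds:
\begin{itemize}
\item degree one and weight at most $k+1$;
\item degree two and weight at most $k+2$;
\item degree three, with at most $k$ derivatives in all;
\item degree at least four and weight at most $k+3$.
\end{itemize}
Except for degree three, these are $O(\eta L^{k-1/2})$ in $L^\infty L^2$, by \eqref{B:3} and Lemma \ref{E:Lemma3}(a). For degree three, the Gagliardo-Nirenberg inequalities and \eqref{E:2} give the $L^1L^2$ bound
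\[
 C\norm\cA_{L^2L^\infty}^2\norm\cA_{L^\infty H^k}\lesssim\delta^2\eta L^{k-1}.
\]
This completes the proof of Lemma \ref{F:Lemma}.

\section{Proof of the trilinear estimate, Part I}\label{G}

In this section we represent arbitrary functions as superpositions of distorted plane waves, and we prove two $L^2$ bounds for such superpositions. The metric is $\delta$-flat with $\delta$ small, and $0\le t\le1$.

\subsection{Optical functions}
For $e\in\mathbb S^2$, let $\psi(t,x,e)$ solve
\[
 \partial_t\psi=|X\psi|,\qquad\psi(0,x,e)=x\cdot e,
\]
where $X\psi=(X_1\psi,X_2\psi,X_3\psi)$. By the method of characteristics, $\psi$ is smooth. The difference $\psi-x\cdot e-t$ is $O(\delta)$ in $C^{10}$ with respect to all the variables, and it vanishes for $|x|\ge13$. Put
\[
 \ell=|X\psi|,\qquad\omega=X\psi/\ell,\qquad\Pi=\tfrac12(1+\omega_a\sigma^a).
\]
Then $\Pi$ is a projection of rank one, and $(\partial_t\psi-\sigma^aX_a\psi)\Pi=0$.

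A prime will indicate that $e$ is replaced by $e'$. We write $\theta=|e-e'|$, which is comparable to the angle between $e$ and $e'$. Since $\omega-e$ is $O(\delta)$ in $C^9$,
\begin{equation}\label{G:1}
 |\omega-\omega'|\ge\theta/2,\qquad\norm{\omega-\omega'}_{C^5_{t,x}}\lesssim\theta .
\end{equation}

We integrate over $(\rho,e)\in\R\times\mathbb S^2$ with respect to $d\mu=\rho^2\,d\rho\,de$. Note that $\rho$ takes both signs, so each frequency $\xi=\rho e$ occurs twice.

\subsection{Two $L^2$ bounds}
In the next two lemmas $t$ is fixed. The amplitudes $m$ are supported in $|x|\le13$, and they need only be measurable in the frequency variables.

\begin{lemma}\label{G:Lemma1}
We have
\[
 \Bigl\Vert\int e^{i\rho\psi}m(x,\rho,e)\,d\mu\Bigr\Vert^2\lesssim\int\norm{m(\cdot,\rho,e)}_{C^4}^2\,d\mu .
\]
\end{lemma}

\begin{proof}
Treat the two signs of $\rho$ separately, and use $\xi=\rho e$ as the variable. The phase is
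\[
 \varphi(x,\xi)=x\cdot\xi\pm t|\xi|+\rho(\psi-x\cdot e-t).
\]
The last term is homogeneous of degree one in $\xi$. Its $x$-derivatives up to order five are Lipschitz in $\xi$, with constant $O(\delta)$. Hence $\varphi(x,\xi)-\varphi(x,\xi')$ has $x$-gradient of length at least $|\xi-\xi'|/2$, and its $x$-derivatives of orders two to five are $O(|\xi-\xi'|)$. Four integrations by parts give
\[
 \Bigl|\int e^{i(\varphi(x,\xi)-\varphi(x,\xi'))}m(x,\xi)\overline{m(x,\xi')}\,dx\Bigr|
 \lesssim\frac{\norm{m(\cdot,\xi)}_{C^4}\norm{m(\cdot,\xi')}_{C^4}}{(1+|\xi-\xi'|)^4}.
\]
Now apply Schur's test.
\end{proof}

\begin{lemma}\label{G:Lemma2}
Let $s=1/2+\nu$ and $\rho_{\min}=\min(|\rho|,|\rho'|)$. Suppose that
\begin{equation}\label{G:2}
 \norm{m(\cdot,\rho,e,\rho',e')}_{C^4}\lesssim\frac{\theta}{1+\rho_{\min}\theta^2}.
\end{equation}
Then
\[
 W=\iint e^{i(\rho\psi+\rho'\psi')}\,m\,\widehat f(\rho e)\,\widehat g(\rho'e')\,d\mu\,d\mu'
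\]
satisfies $\norm W\lesssim\norm f_{H^s}\norm g$.
\end{lemma}

\begin{proof}
For fixed $e'$,
\begin{equation}\label{G:3}
 \int_{\mathbb S^2}\frac{\theta^2\,de}{(1+|\rho|\theta^2)^2}
 =2\pi\int_0^2\frac{\theta^3\,d\theta}{(1+|\rho|\theta^2)^2}
 \lesssim\frac{\log(2+|\rho|)}{\angles\rho^2}.
\end{equation}

Suppose first that $m$ is supported in $|\rho|\le|\rho'|$. At each $x$, the Cauchy-Schwarz inequality in $(\rho,e)$ gives
\[
 |W|^2\lesssim\norm f_{H^s}^2\int\angles\rho^{-2s}\Bigl|\int e^{i\rho'\psi'}m\,\widehat g(\rho'e')\,d\mu'\Bigr|^2d\mu .
\]
Integrate in $x$, apply Lemma \ref{G:Lemma1} for each $(\rho,e)$, and use \eqref{G:3}. The result is
\[
 \norm W^2\lesssim\norm f_{H^s}^2\norm g^2\int_\R\angles\rho^{-2s}\log(2+|\rho|)\,d\rho,
\]
and the integral converges because $s>1/2$.

If $m$ is supported in $|\rho'|<|\rho|$, we apply the Cauchy-Schwarz inequality in $(\rho',e')$ instead. The same steps then give
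\[
 \norm W^2\lesssim\norm g^2\int|\widehat f(\rho e)|^2\int_{|\rho'|<|\rho|}\log(2+|\rho'|)\,d\rho'\,d\mu
 \lesssim\norm g^2\norm f_{H^s}^2 .
\]
The general case is a sum of these two.
\end{proof}

\subsection{Variation of constants}
For $\C^2$-valued $f$, define
\[
 \sP(t)f=(2\pi)^{-3}\int e^{i\rho\psi}\,\Pi\,\widehat f(\rho e)\,d\mu .
\]

\begin{lemma}\label{G:Lemma3}
Every smooth, compactly supported $a:[0,1]\times\R^3\to\C^2$ can be written as $a(t)=\sP(t)f(t)$, where $f$ is absolutely continuous with values in $H^1$ and
\[
 \norm f_{L^\infty H^i}+\norm{\partial_tf}_{L^1H^i}\lesssim\norm a_{S^i}\qquad(i=0,1).
\]
\end{lemma}

\begin{proof}
At $t=0$ the function $\omega$ is odd in $e$, so $\Pi(0,x,e)+\Pi(0,x,-e)=1$. Hence $\sP(0)$ is the identity.

Since $(\partial_t\psi-\sigma^aX_a\psi)\Pi=0$, the operator $\cD_0\sP(t)$ has the same form as $\sP(t)$, with $\Pi$ replaced by $\cD_0\Pi$. This amplitude is $O(\delta)$ in $C^5$ and is supported in $|x|\le13$. By Lemma \ref{G:Lemma1}, applied also after one differentiation, $\cD_0\sP(t)$ has norm $O(\delta)$ on $L^2$ and on $H^1$.

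Let $\mathsf U(t)$ be the solution group of $\cD_0$. By the energy inequality it is uniformly bounded on both spaces for $|t|\le1$. Duhamel's formula gives
\[
 \sP(t)=\mathsf U(t)\bigl(1+\mathsf R(t)\bigr),\qquad
 \mathsf R(t)=\int_0^t\mathsf U(-t')\,\cD_0\sP(t')\,dt' .
\]
On both spaces, $\mathsf R$ has norm $O(\delta)$ and is Lipschitz in $t$ with constant $O(\delta)$. We may therefore take
\[
 f(t)=(1+\mathsf R(t))^{-1}\mathsf U(-t)a(t).
\]
The estimates follow, because $\partial_t(\mathsf U(-t)a)=\mathsf U(-t)\cD_0a$.
\end{proof}

\section{Proof of the trilinear estimate, Part II}\label{H}

We now prove Theorem \ref{C:Thm2}. Normalize $\norm\chi_{C^5}=1$, and write $a=\sP f$ and $b=\sP g$ as in Lemma \ref{G:Lemma3}. By interpolation and H\"older's inequality,
\begin{align*}
 \mathcal M&:=\bigl(\norm f_{L^\infty H^s}+\norm{\partial_tf}_{L^1H^s}\bigr)\bigl(\norm g_{L^\infty L^2}+\norm{\partial_tg}_{L^1L^2}\bigr)\\
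 &\lesssim\norm a_{S^0}^{1-s}\norm a_{S^1}^s\norm b_{S^0}.
\end{align*}
So it suffices to bound the integral by $C\mathcal M\norm c_{S^0}$. We may assume that $\widehat f$ and $\widehat g$ are supported in a bounded set, since our bounds will not depend on this set and we can pass to the limit.

With $\Psi=\rho\psi+\rho'\psi'$, we have
\begin{equation}\label{H:1}
 \chi\det(a,b)=\iint e^{i\Psi}\,q\bigl[\widehat f(t,\rho e),\widehat g(t,\rho'e')\bigr]\,d\mu\,d\mu',
\end{equation}
where $q$ is the bilinear form
\[
 q[z,z']=(2\pi)^{-6}\chi\det(\Pi z,\Pi'z').
\]
Since $\Pi$ has rank one, we can replace $\Pi'$ by $\Pi'-\Pi$ in this formula. Then \eqref{G:1} gives the null form bound
\begin{equation}\label{H:2}
 \norm q_{C^5_{t,x}}\lesssim\theta .
\end{equation}
Split \eqref{H:1} as $Q_1+Q_2$, according as $\rho_{\min}\theta^2\le1$ or $\rho_{\min}\theta^2>1$. These conditions do not involve $t$ or $x$.

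\subsection{The case $\rho_{\min}\theta^2\le1$}
Here \eqref{H:2} implies \eqref{G:2}. Lemma \ref{G:Lemma2} gives $\norm{Q_1}_{L^\infty L^2}\lesssim\mathcal M$, so the contribution of $Q_1$ is $O(\mathcal M\norm c_{S^0})$.

\subsection{The case $\rho_{\min}\theta^2>1$}
For any $\C^2$-valued amplitude $m$,
\[
 \cD_0(e^{i\Psi}m)=e^{i\Psi}(i\sK m+\cD_0m),\qquad
 \sK=\rho\ell(1-\omega_a\sigma^a)+\rho'\ell'(1-\omega_a'\sigma^a).
\]
The determinant of $\sK$ is
\[
 (\rho\ell+\rho'\ell')^2-|\rho\ell\omega+\rho'\ell'\omega'|^2=\rho\rho'\ell\ell'\,|\omega-\omega'|^2 .
\]
By \eqref{G:1}, the function $|\omega-\omega'|^{-2}$ is $O(\theta^{-2})$ in $C^5_{t,x}$. Hence
\[
 \norm{\sK^{-1}}_{C^5_{t,x}}\lesssim\frac{|\rho|+|\rho'|}{|\rho\rho'|\,\theta^2}\lesssim\frac1{\rho_{\min}\theta^2}.
\]
Together with \eqref{H:2}, this shows that in the present case the amplitude $m=(i\sK)^{-1}\zeta\,q$ satisfies
\[
 \norm m_{C^5_{t,x}}\lesssim\frac1{\rho_{\min}\theta}\lesssim\frac\theta{1+\rho_{\min}\theta^2}.
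\]
Thus \eqref{G:2} holds both for $m$ and for $\cD_0m$.

Define
\[
 W=\iint_{\rho_{\min}\theta^2>1}e^{i\Psi}\,m\bigl[\widehat f,\widehat g\bigr]\,d\mu\,d\mu' .
\]
Then
\[
 \cD_0W=\zeta Q_2+W_1+W_2 .
\]
Here $W_1$ is defined like $W$, with $m$ replaced by $\cD_0m$. The term $W_2$ is the sum of the two expressions in which $f$ or $g$ is replaced by its time derivative. By Lemma \ref{G:Lemma2},
\[
 \norm W_{L^\infty L^2}+\norm{W_1}_{L^1L^2}+\norm{W_2}_{L^1L^2}\lesssim\mathcal M .
\]
Finally, integration by parts gives
\begin{align*}
 \int_0^T\!\!\int(\cD_0W,c)\,dx\,dt
 &=\Bigl[\int(W,c)\,dx\Bigr]_0^T-\int_0^T\!\!\int(W,\cD_0c)\,dx\,dt\\
 &\quad+\int_0^T\!\!\int(\partial_jX_a^j)(\sigma^aW,c)\,dx\,dt .
\end{align*}
Each term on the right is $O(\mathcal M\norm c_{S^0})$, and so are the integrals of $(W_1,c)$ and $(W_2,c)$. The same bound therefore holds for the integral of $Q_2\,(\zeta,c)$. This concludes the proof of Theorem \ref{C:Thm2}.

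\section{Summation of the local pieces}\label{I}

Here we prove Theorem \ref{C:Thm1}. Take $t_0=0$ and set
\[
 r=\Lambda^{-\nu},\qquad L=r\Lambda .
\]
By \eqref{B:1} and \eqref{B:2}, $\norm{u_j(0)}\lesssim\Lambda^j$ for $0\le j\le k$.

\subsection{Localization and rescaling}
Choose a maximal $r$-separated set of points $p\in M$, and let $B(p,R)$ denote geodesic balls. By bounded geometry, the balls $B(p,10r)$ have bounded overlap. There is also a partition of unity $\{\chi_p\}$, subordinate to the balls $B(p,2r)$, whose derivatives of order $j$ are $O(r^{-j})$.

Fix $p$ and use normal coordinates centred at $p$. Rescale space and time by $1/r$, and multiply $A$ and $\phi$ by $r$. This produces data for Y-M-H with potential $U_r$. The rescaled metric differs from the Euclidean one by $O(r^2)$ in $C^{k+20}(\Ball_{11})$. So if $\Lambda_0$ is large, it agrees on $\Ball_{10}$ with a $\delta$-flat metric. The rescaling multiplies the $L^2$ norm of $\phi$ by $r^{-1/2}$, and that of $u_j$ by $r^{j+1/2}$.

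Hence the rescaled data satisfy the bounds assumed in Lemma \ref{F:Lemma}, with
\[
 \eta_p=r^{-1/2}\norm{\phi(0)}_{L^2(B(p,10r))}+r^{1/2}\sum_{j=0}^k\Lambda^{-j}\norm{u_j(0)}_{L^2(B(p,10r))}.
\]
By H\"older's inequality, \eqref{B:2} and the bounded overlap,
\begin{equation}\label{I:1}
 \eta_p\lesssim r^{1/2},\qquad\sum_p\eta_p^2\lesssim r^{-1}.
\end{equation}
In particular $\eta_pL^\gamma\lesssim\Lambda^{-\nu/4}$. Thus Lemma \ref{F:Lemma} applies for every $p$, provided $\Lambda_0$ is large.

\subsection{Existence}
Undo the scaling, and put each local solution in the temporal gauge which matches the given data at $t=0$. By uniqueness in domains of dependence, these solutions agree on the overlaps of the cylinders $[0,r]\times B(p,5r)$. They therefore define a smooth solution on $[0,r]\times M$.

Square summing \eqref{F:1} and \eqref{F:2} over $p$, we see that $\phi,u_0,\dots,u_k$ are bounded in $L^2(M)$ on $[0,r]$. The energy flux is $O(|u|^2)$, hence integrable, so the energy is conserved.

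\subsection{The increment}
Consider the rescaled solution near $p$, in the gauge of Lemma \ref{F:Lemma}, and let $T\le1$. The function $\chi_p$, multiplied by the volume density, is bounded in $C^5$ and is supported where $\tilde\chi=1$. Apply Theorem \ref{C:Thm2} to each term \eqref{D:6}. By \eqref{D:7} and \eqref{F:1},
\[
 \Bigl|\int_0^T\!\!\int\chi_p\,\mathcal N\Bigr|\lesssim\eta_p^3L^{j_1+s}L^{j_2}L^{j_3}=\eta_p^3L^{2k-1/2+\nu}.
\]
By \eqref{D:5}, \eqref{F:1} and \eqref{F:2},
\[
 \int_0^T\!\!\int\chi_p|\mathcal R|\lesssim\eta_p^2L^{2k-1/2}.
\]
The constant in \eqref{D:5} is uniform here, since the rescaling decreases the Riemann tensor and its derivatives.

The function $\mathcal N+\mathcal R=\partial_t|u_k|^2-\dv\mathcal F$ is gauge invariant, and the rescaling multiplies its space-time integral by $r^{2k+1}$. In the original variables we conclude from \eqref{I:1} that, for $0\le t\le r$,
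\begin{align*}
 \sum_p\Bigl|\int_0^t\!\!\int_M\chi_p(\mathcal N+\mathcal R)\Bigr|
 &\lesssim r^{-2k-1}(r\Lambda)^{2k-1/2+\nu}\sum_p\eta_p^2\\
 &\lesssim r^{-5/2}\Lambda^{2k-1/2+\nu}\le\Lambda^{2k-1/2+4\nu}.
\end{align*}
Now integrate \eqref{D:4} against finite partial sums of the $\chi_p$, and let these sums increase to one. Their gradients are $O(1/r)$ and eventually vanish on any compact set. Since $\mathcal F$ is integrable, its contribution tends to zero, and we obtain \eqref{C:1}.

This completes the proof of Theorem \ref{C:Thm1}, and hence of Theorem \ref{A:Thm1}.

\section{Pointwise estimates for the field}\label{J}

Here we prove Theorem \ref{A:Thm2}. On a three-manifold of bounded geometry, a scalar function satisfies
\[
 \norm f_{L^\infty}^2\lesssim\norm f_{L^6}\bigl(\norm f_{L^6}+\norm{\nabla f}_{L^6}\bigr).
\]
Apply this to $f=|u|$. By Kato's inequality and \eqref{B:1},
\[
 \norm u_{L^\infty}^2\lesssim\bigl(\norm{u_0}+\norm{u_1}\bigr)\bigl(\norm{u_0}+\norm{u_1}+\norm{u_2}\bigr).
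\]
By Theorem \ref{A:Thm1} with $k=1$ and $k=2$, the right hand side is at most a data-dependent constant times $(1+|t|)^{6+2\varepsilon}$. This proves Theorem \ref{A:Thm2}.

The pure Yang-Mills equations are conformally invariant, which extends the result to other space-times.

\begin{remark}
The exterior of a Schwarzschild black hole of mass $m$ is conformal to $\R\times M$, where $M=\R\times\mathbb S^2$ carries the optical metric $h=dr_*^2+f^2\,d\Omega^2$ and $f=r(1-2m/r)^{-1/2}$. Here $f\ge3\sqrt3\,m$, and all $r_*$-derivatives of $\log f$ are bounded. So $h$ has bounded geometry. Hence any smooth Yang-Mills field whose data satisfy our hypotheses with $k=2$, relative to $h$, is $O(|t|^{3+\varepsilon})$ as $|t|\to\infty$, on every compact range of $r>2m$. No symmetry or smallness is required.
\end{remark}

\begin{remark}
On a cosmological space-time with metric $a(t)^2(-dt^2+h)$, the physical size of the curvature is $a^{-2}(|E|+|B|)$. By Theorem \ref{A:Thm2} this is $O(a^{-2}t^{3+\varepsilon})$ as the conformal time $t$ tends to infinity. For the spatially flat dust model on a torus, $a=t^2$, so the curvature of every smooth Yang-Mills field decays uniformly.
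\end{remark}

\end{document}
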